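\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newcommand{\III}{I\hspace{-0.1cm}I\hspace{-0.1cm}I}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dS}{\mathrm{d}\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Convex domains in hyperbolic space are determined by their boundary data}
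\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global rigidity theorem for convex domains in $\HH^3$. Each part of the boundary carries a conformal structure at infinity, an induced metric, or a third fundamental form. No regularity is assumed where the induced metric is given. The proof is a count of fixed points.

It follows that the convex domains constructed by Chen and Schlenker from data on the two sides of a quasi-circle are unique. We also prove their existence for all smooth complete induced metrics of curvature greater than $-1$, and for third fundamental forms in the full range proposed by those authors. Other consequences are that a quasi-circle is determined by the gluing map of its convex hull, and that a compact hyperbolic $3$-manifold with arbitrary convex boundary is determined by its boundary metric.
\end{abstract}

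\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Weyl problem and its dual}

By work of Alexandrov and Pogorelov \cite{Al,Po}, a smooth metric of curvature greater than $-1$ on the sphere is the boundary metric of exactly one convex body in $\HH^3$. Schlenker \cite{S1} proved the dual statement, following the polyhedral theorem of Hodgson and Rivin \cite{HR}. The third fundamental form $\III$ determines a smooth strictly convex body, and it can be any metric of curvature less than $1$ whose closed geodesics are longer than $2\pi$.

For an unbounded convex set, the boundary at infinity has to be taken into account. We call \emph{convex domain} a closed convex set $\Omega\subset\HH^3$ with non-empty interior. Its \emph{full boundary} $\Sigma=\partial\Omega\cup\partial_\infty\Omega$ is the oriented sphere that bounds its closure $\bar\Omega$ in the projective model. A smooth part of $\partial\Omega$ is \emph{strictly convex} if its shape operator is positive definite.

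\subsection{The Weyl problem for unbounded convex domains}

\begin{definition}
Let $\cC\subset\CP^1$ be a quasi-circle, with complementary disks $D_-$ and $D_+$. \emph{Boundary data} assign to each of these disks $D$ a type, which is $\infty$, $I$ or $\III$, and for the last two types a smooth complete conformal metric $h$ on $D$.

A \emph{realization} is a convex domain $\Omega$ with an orientation-preserving homeomorphism $\phi:\CP^1\to\Sigma$ such that $\phi(\cC)\subset\partial_\infty\HH^3$ and, on each disk $D$:
\begin{itemize}
\item in type $\infty$, $\phi$ is a holomorphic map to $\partial_\infty\HH^3$;
\item in type $I$, $\phi$ maps $(D,h)$ to $\HH^3$ and preserves the lengths of curves;
\item in type $\III$, $\phi$ is a smooth strictly convex embedding in $\HH^3$, and $\phi^*\III=h$.
\end{itemize}
\end{definition}

\begin{theorem}\label{tm:main}
Consider boundary data on the two sides of a quasi-circle.
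\begin{enumerate}[(1)]
\item If the metrics of type $\III$ have curvature bounded from below, then any two realizations differ by an isometry of $\HH^3$.
\item Suppose that the metrics of type $I$ have curvature greater than $-1$, and that those of type $\III$ have curvature in $[-1/\epsilon,1-\epsilon]$ for some $\epsilon\in(0,1)$ and have no closed geodesic of length at most $2\pi$. Then a realization exists.
\end{enumerate}
\end{theorem}

Chen and Schlenker \cite[Theorem 1.2]{CS} proved existence for metrics bounded by a multiple of the hyperbolic metric of $D$, with curvature in $[-1+\epsilon,1/\epsilon]$ in type $I$ and in $[-1/\epsilon,0]$ in type $\III$. Theorem \ref{tm:main} adds uniqueness in all five of their cases. It removes the boundedness hypothesis, and the pinching in type $I$. In type $\III$ it reaches the range that they propose after their theorem. The uniqueness question is also raised in \cite[Section 3]{S3}.

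\subsection{Rigidity of general convex domains}

Uniqueness is deduced from a statement that involves no group action and no curvature bound.

\begin{definition}\label{df:equiv}
Let $\Omega_1,\Omega_2$ be convex domains. An orientation-preserving homeomorphism $f:\Sigma_1\to\Sigma_2$ is a \emph{boundary equivalence} if there is a closed set $Z\subset\partial_\infty\Omega_1$, with $f(Z)\subset\partial_\infty\Omega_2$, such that the following holds.
\begin{enumerate}[(a)]
\item The graph of $f|_Z$ has zero $2$-dimensional Hausdorff measure in $\CP^1\times\CP^1$.
\item Each component $S$ of $\Sigma_1\setminus Z$ has one of three types:
\begin{itemize}
\item[($\infty$)] $S$ and $f(S)$ lie in $\partial_\infty\HH^3$, and $f|_S$ is holomorphic;
\item[($I$)] $S$ and $f(S)$ lie in $\HH^3$, and $f|_S$ preserves the lengths of curves;
\item[($\III$)] $S$ and $f(S)$ are smooth strictly convex surfaces in $\HH^3$ with complete third fundamental forms, and $f|_S$ is an isometry between these forms.
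\end{itemize}
\end{enumerate}
\end{definition}

\begin{theorem}\label{tm:rigid}
Every boundary equivalence is the restriction of an isometry of $\HH^3$.
\end{theorem}

Some condition on $Z$ is needed, since for $\Omega_1=\Omega_2=\HH^3$ this is a removability statement for conformal maps.

\subsection{Convex domains in convex co-compact manifolds}

Let $\Gamma$ be a non-elementary, torsion-free, convex co-compact Kleinian group with limit set $\Lambda$. Let $\Omega$ be a $\Gamma$-invariant convex domain such that $N=\Omega/\Gamma$ has compact boundary. We call $N$ a \emph{convex piece} of $\HH^3/\Gamma$. Adding its surfaces at infinity gives the compact manifold $\bar N=(\bar\Omega\setminus\Lambda)/\Gamma$.

\begin{theorem}\label{tm:cc}
Let $N_1,N_2$ be convex pieces, and let $f:\bar N_1\to\bar N_2$ be an orientation-preserving homeomorphism. Suppose that its restriction to each boundary component is of type $\infty$, $I$ or $\III$, in the sense of Definition \ref{df:equiv}(b). Then $f$ is homotopic to an isometry which agrees with $f$ on $\partial\bar N_1$.
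\end{theorem}

This extends the uniqueness part of \cite[Theorem 1.6]{CS} in two ways. The boundary may be compressible, and the components of type $I$ may be arbitrary convex surfaces, for instance polyhedral or pleated ones. In Section \ref{sc:appl} we obtain uniqueness in \cite[Theorem 1.5]{CS}, and we show that quasi-circles are determined by the gluing maps of Bonsante, Danciger, Maloni and Schlenker \cite{BDMS}.

\subsection{Recent related results}

For compact pieces with smooth strictly convex boundary of a single type, Theorem \ref{tm:cc} is due to Schlenker \cite{S2}. Prosanov proved it for Fuchsian manifolds with arbitrary convex boundary \cite{P1}, and for a class of boundaries of polyhedral type \cite{P2}. Dular and Schlenker \cite{DS} recently proved Thurston's conjecture that a convex core is determined by its boundary metric. For non-Fuchsian manifolds this is the case of Theorem \ref{tm:cc} in which both pieces are convex cores. They also prove infinitesimal rigidity, which we do not.

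Without a group action, rigidity for the induced metric was obtained by Luo, Luo and Rao \cite{LLR} for ideal boundaries of zero length. Zhao \cite{Z1} allowed round disk components, and treated in particular ideal boundaries made of countably many round disks and points. Existence results for unbounded domains can be found in \cite{BDMS,S4,Z2}.

The proof of Theorem \ref{tm:rigid} uses neither deformations nor the Pogorelov map. Counting fixed points of positive index is a known route to rigidity in conformal geometry, see He and Schramm \cite{HS}. Here we count fixed points in dimension three, and compare the counts for the two orientations. For existence we follow the quasifuchsian approximation scheme of \cite{BDMS,CS}, and replace their uniform bounds on principal curvatures by an integral estimate.

We do not treat non-smooth dual data such as bending laminations, nor existence in Theorem \ref{tm:cc}. In Theorem \ref{tm:main} we do not claim that the Jordan curve $\phi(\cC)$ is a quasi-circle.

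\section{Background material}

\subsection{The hyperbolic and de Sitter spaces}

In $\R^{3,1}$, let $\HH^3$ be the set of future unit timelike vectors and $\dS^3$ the set of unit spacelike vectors. Ideal points are future null rays. An \emph{isometry} is an element of $O(3,1)$ that preserves $\HH^3$; it may reverse the orientation. Isometries act on the space
$$\cB=\HH^3\cup\partial_\infty\HH^3\cup\dS^3$$
of all rays which are not past causal.

Fix $o\in\HH^3$, let $S^2$ be the unit sphere of $o^\perp$, and identify $\omega\in S^2$ with the ideal point $[o+\omega]$. Each $y\in\cB\setminus\{o\}$ is spanned by a unique vector $\cos\alpha\,o+\sin\alpha\,\omega$ with $0<\alpha<3\pi/4$. We write $\theta(y)=\omega$. These polar coordinates identify $\cB$ with an open ball. On $\HH^3$, $r$ denotes the distance to $o$.

A vector $n\in\dS^3$ defines the open disk $D(n)$ of ideal points $[\ell]$ with $\la\ell,n\ra>0$. If $n=\sinh\tau\,o+\cosh\tau\,\omega$, this disk is centered at $\omega$, and the plane $n^\perp$ is orthogonal to the line from $o$ to $\omega$ at signed distance $\tau$. If $D(n)$ and $D(n')$ have disjoint closures, then $\la n,n'\ra<-1$ and $n+n'$ is future timelike. If they are disjoint and their closures meet, then $\la n,n'\ra=-1$.

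\subsection{The nearest point projection}

Let $o$ be an interior point of a convex domain $\Omega$. Then $\theta:\Sigma\to S^2$ is a homeomorphism. The nearest point projection extends to a continuous retraction $\pi:\overline{\HH^3}\to\bar\Omega$. It divides the length of a curve at distance at least $s$ from $\Omega$ by at least $\cosh s$, see \cite{EM}.

If $y\notin\bar\Omega$, then $\pi(y)\in\partial\Omega$, and the segment from $\pi(y)$ to $y$ misses the rays from $o$ to $\partial_\infty\Omega$. So $\theta(y)$ and $\theta(\pi(y))$ lie in the same component of $S^2\setminus\partial_\infty\Omega$.

Projecting the sphere of radius $R$ about $o$ gives $\int_{\partial\Omega\cap\{r<R\}}\cosh^2(R-r)\,dA\le4\pi\sinh^2R$. Letting $R\to\infty$, we get
\begin{equation}\label{eq:area}
\int_{\partial\Omega}e^{-2r}\,dA\le4\pi .
\end{equation}

\subsection{Dual surfaces}

Consider a smooth strictly convex open subset of $\partial\Omega$, with position $x$, outward unit normal $n$ and shape operator $B$. Put $b=B^{-1}$. Then $\III=\la dn,dn\ra$ and, with $\nabla$ the Levi-Civita connection of $\III$,
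\begin{equation}\label{eq:gauss}
dx=dn\circ b,\qquad \nabla dn=-\III(\cdot,\cdot)\,n+\III(b\,\cdot,\cdot)\,x .
\end{equation}
The curvature of $\III$ is $1-\det b$. Write $n=\sinh\tau\,o+\cosh\tau\,\omega$. Then $0<\tau\le r$, and
\begin{equation}\label{eq:III}
\III=\cosh^2\tau\,|d\omega|^2-d\tau^2 .
\end{equation}
The hyperbolic Gauss map $[x+n]$ is injective. Its Jacobian is $\det(1+B)/(\cosh r+\sinh\tau)^2\ge e^{-2r}\tr B$. Therefore
\begin{equation}\label{eq:mean}
\int e^{-2r}\tr b\;dA_{\III}=\int e^{-2r}\tr B\;dA\le4\pi .
\end{equation}

\begin{lemma}\label{lm:dual}
Let $S$ be a smooth strictly convex component of $\partial\Omega$ on which $\III$ is complete, and let $U=\theta(S)$.
\begin{enumerate}[(1)]
\item The closure of $D(n(x))$ lies in $U$ for all $x\in S$.
\item The map $\omega=\theta\circ n$ is a diffeomorphism from $S$ to $U$.
\item If points $x_k$, each on a component of this kind, converge to an ideal point $\xi$, then the disks $D(n(x_k))$ shrink to $\xi$.
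\end{enumerate}
\end{lemma}

\begin{proof}
(1) By strict convexity, the closed support plane at $x$ meets $\bar\Omega$ only at $x$. So the closed disk misses $\partial_\infty\Omega$. It contains $\theta(x)$, hence it lies in $U$.

(2) By \eqref{eq:III}, $\omega$ is a local diffeomorphism. It is injective, because two support planes with the same $\omega$ bound nested half-spaces and so coincide. Since $n^\perp$ meets $\Omega$, $\tau$ is bounded as long as $\omega$ stays in a compact subset of $U$. By \eqref{eq:III} and completeness, smooth paths in $U$ lift to $S$. Thus $\omega$ is onto.

(3) It suffices to show that $\tau(x_k)\to\infty$. Otherwise a subsequence of $n(x_k)$ converges to some $n\in\dS^3$. The disk $D(n)$ misses $\partial_\infty\Omega$ and meets $D(n(x_k))$ for large $k$. So these $x_k$ lie on a single component $S$, and $\omega(x_k)$ converges in $\theta(S)$. By (2), $x_k$ converges in $S$, a contradiction.
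\end{proof}

\subsection{Two standard tools}

The \emph{index} of an isolated fixed point of a continuous map $\Psi$ is the local degree of $y\mapsto y-\Psi(y)$ in a chart. It is $1$ for a contraction, and it is the sign of $\det(1-d\Psi)$ when $\Psi$ is smooth and this determinant is non-zero. If the index is non-zero, every map $C^0$-close to $\Psi$ has a fixed point nearby.

We denote by $h_0$ the hyperbolic metric of a conformal disk. By Yau's Schwarz lemma \cite{Y}, a complete conformal metric $h$ of curvature at least $-\kappa$, with $\kappa>0$, satisfies
\begin{equation}\label{eq:yau}
h\ge h_0/\kappa .
\end{equation}

\section{Global rigidity}

\subsection{General overview}

In this section $f:\Sigma_1\to\Sigma_2$ is a boundary equivalence. We extend $f$ and $f^{-1}$ to the exteriors of the two domains. After moving $\Omega_2$ by an isometry $A$, we look at the fixed points, which we call contacts and divide into attracting and repelling ones.

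For generic $A$ there are exactly two contacts if $A$ preserves the orientation, and equally many of each sort if $A$ reverses it. Since three points lie on a plane, a reflection lets us compare the two counts. This rules out two attracting contacts, which in turn forces $f$ to preserve distances in $\HH^3$.

\subsection{Extension to the exterior}

Choose interior points $o_i\in\Omega_i$. As in \cite{CS}, let $\Sigma_i^*\subset\cB$ be obtained from $\Sigma_i$ by replacing each point of type $\III$ by its normal. By Lemma \ref{lm:dual}, this replacement is a homeomorphism, and $\Sigma^*_i$ is a continuous radial graph about $o_i$. Let $E_i\subset\cB$ be the closed region outside $\Sigma_i^*$. Let $f^*:\Sigma_1^*\to\Sigma_2^*$ be the map induced by $f$.

We define $\Psi_1:E_1\to\cB$, using the base point $o=o_1$ and the projection $\pi$ to $\bar\Omega_1$. Let $y\in E_1$. Suppose first that $\theta(y)$ is not the direction of a point of type $\III$. We then set
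$$\Psi_1(y)=f(\pi(y))\quad\text{if } y\in\overline{\HH^3},\qquad \Psi_1(y)=f(\pi(\theta(y)))\quad\text{if } y\in\dS^3 .$$

Now let $S$ be a component of type $\III$. Through $f$, we consider the data $x_i,n_i,b_i$ of both surfaces as defined on $S$. For $p\in S$, define $g_p\in O(3,1)$ by
$$g_px_1=-x_2,\qquad g_pn_1=n_2,\qquad g_p\circ dn_1=dn_2\qquad\text{at }p .$$
It reverses time. Its determinant is $-1$, because $f$ preserves the orientation and $b_i>0$. Write $n_1(p)=\sinh\tau\,o+\cosh\tau\,\omega$. The points of $E_1$ in the direction $\omega$ are
\begin{equation}\label{eq:y}
y=\sinh t\,o+\cosh t\,\omega=\frac{\cosh t}{\cosh\tau}\,n_1-\sigma o,\qquad \sigma=\frac{\sinh(\tau-t)}{\cosh\tau},\quad t\le\tau .
\end{equation}
For these points we set $\Psi_1(y)=g_py$. Since $-g_po$ is future timelike and $\sigma\geq 0$,
\begin{equation}\label{eq:incl}
D(\Psi_1(y))\subset D(n_2(p)),\qquad\la\Psi_1(y),o_2\ra<0 .
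\end{equation}

\begin{lemma}\label{lm:ext}
The map $\Psi_1$ is continuous, extends $f^*$, and has relatively compact image in $\cB$.
\end{lemma}

\begin{proof}
Continuity has to be checked only for points $y_k$ of the form \eqref{eq:y} whose directions converge to some $\xi\in Z$. The corresponding points $p_k$ converge to $\xi$, so $f(p_k)\to f(\xi)$. By \eqref{eq:incl} and Lemma \ref{lm:dual}(3), $\Psi_1(y_k)\to f(\xi)$. This is the value of $\Psi_1$ at all points of $E_1$ in the direction $\xi$. The second assertion is clear. Finally, the image lies in the compact subset $\{\la\cdot,o_2\ra\le0\}$ of $\cB$.
\end{proof}

We define $\Psi_2:E_2\to\cB$ in the same way from $f^{-1}$.

\subsection{Contacts and their indices}

Let $A$ be an isometry, and let $\varepsilon=\det A=\pm1$.

\begin{lemma}\label{lm:index}
Every fixed point $y$ of $A\Psi_1$ in the interior of $E_1$ is isolated. Either $y\in\HH^3$ and its index is $1$, or $y\in\dS^3$ and its index is $\varepsilon$. The same holds for $\Psi_2A^{-1}$ in the interior of $AE_2$.
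\end{lemma}

\begin{proof}
By symmetry we only consider $A\Psi_1$. If $\theta(y)\in\partial_\infty\Omega_1$, then $y\in\dS^3$ while $\Psi_1(y)$ is ideal, so $y$ is not fixed.

If $\theta(y)$ is the direction of a point of type $I$, then $\Psi_1(y)\in\HH^3$, so $y\in\HH^3\setminus\Omega_1$. On a small ball about $y$, $\pi$ shortens curves by a definite factor, and $Af$ preserves the lengths of their images. So $A\Psi_1$ is a contraction of this ball.

It remains to treat a point \eqref{eq:y} with $\sigma>0$. For $e\in T_pS$, let $N_e=g_p^{-1}dg(e)$, which is skew-symmetric, and let $V=dn_1((b_1+b_2)e)$. We differentiate the relations defining $g$ and use \eqref{eq:gauss}. This gives $N_en_1=0$ and $N_ex_1=-V$, and shows that $N_e$ maps $dn_1(T_pS)$ into $\R x_1$. Hence
$$N_ew=\la w,x_1\ra V-\la w,V\ra x_1\qquad\text{for all }w\in\R^{3,1}.$$
By skew-symmetry, $N_ey=-\sigma N_eo$ lies in the spacelike plane $H=\{o,n_1\}^\perp=d\omega(T_pS)$. For $e'\in T_pS$,
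$$\cosh\tau\,\la N_ey,d\omega(e')\ra=\la N_ey,dn_1(e')\ra=\sigma\cosh r\;\III((b_1+b_2)e,e') .$$
So the formula $P(\cosh t\,d\omega(e))=N_ey$ defines a positive definite symmetric operator $P$ on $H$. In the orthogonal splitting $T_y\dS^3=\R\partial_t\oplus H$, we obtain
$$d_y(A\Psi_1)=L\circ\big(1\oplus(1+P)\big),\qquad L=Ag_p|_{y^\perp}.$$
Here $L$ is a time-reversing Lorentz transformation of $y^\perp$, with determinant $-\varepsilon$.

No operator of this form has the eigenvalue $1$. Indeed, suppose that $v_0+v_H$ is fixed. Comparing Lorentz norms gives $|(1+P)v_H|=|v_H|$, so $v_H=0$. Then $Lv_0=v_0$, so $v_0=0$ because $L$ reverses time.

The sign of $\det(1-d_y(A\Psi_1))$ therefore does not change when we deform $P$ to the identity and $L$ to $(-1)\oplus L_0$, where $L_0\in O(2)$ and $\det L_0=\varepsilon$. It is the sign of $2\det(1-2L_0)$, which is $\varepsilon$.
\end{proof}

\begin{definition}
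The \emph{contacts} of $A$ are the points of the three kinds below. Contacts of different kinds are counted separately.
\begin{center}
\begin{tabular}{l|c|c}
& \emph{attracting} & \emph{repelling}\\ \hline
fixed points of $A\Psi_1$ in the interior of $E_1$ & in $\HH^3$ & in $\dS^3$\\
fixed points of $\Psi_2A^{-1}$ in the interior of $AE_2$ & in $\dS^3$ & in $\HH^3$\\
fixed points of $Af$ of type $\infty$ with $|(Af)'|\ne1$ & $|(Af)'|<1$ & $|(Af)'|>1$
\end{tabular}
\end{center}
\end{definition}

At a contact of the third kind, $Af$ is holomorphic or antiholomorphic according to $\varepsilon$. So its index is $1$ if the contact is attracting, and $\varepsilon$ if it is repelling. We will use two properties of contacts.
\begin{itemize}
\item[(C1)] A contact persists under small perturbations of $A$, since its index is non-zero.
\item[(C2)] If a reflection $R$ of $\HH^3$ fixes a vector representing a contact of $A$, then this point is also a contact of $RA$.
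\end{itemize}
In both cases the contact keeps its kind, and remains attracting or repelling.

\subsection{Counting contacts}

We attach to each $p\in\Sigma_1\setminus Z$ two vectors of $\R^{3,1}$ with the same norm:
$$(X_1(p),X_2(p))=\begin{cases}(p,\,f(p))&\text{in type }I,\\ (n_1(p),\,n_2(p))&\text{in type }\III,\\ \big(o+p,\ (o+f(p))/|f'(p)|\big)&\text{in type }\infty.\end{cases}$$
Derivatives are measured in the metric of $S^2$. Isometries satisfy $A(o+\zeta)=(o+A\zeta)/|A'(\zeta)|$. So in type $\infty$ the relation $AX_2(p)=e^sX_1(p)$ means that $Af(p)=p$ and $|(Af)'(p)|=e^{-s}$.

We say that $A$ is \emph{generic} if $Af$ has no fixed point in $Z$, and $AX_2(p)\ne X_1(p)$ for all $p\notin Z$.

\begin{lemma}\label{lm:generic}
Almost every isometry is generic.
\end{lemma}

\begin{proof}
The isometry group has dimension $6$. The triples $(A,z,w)$ with $Aw=z$ form a smooth bundle over $\CP^1\times\CP^1$, with fibers of dimension $4$. By Definition \ref{df:equiv}(a), its part over the graph of $f|_Z$ has zero $6$-dimensional Hausdorff measure. So does the projection of this part to the group.

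For the second condition, the isometries with $AX_2(p)=X_1(p)$ form a coset of dimension $3$, and the pairs $(X_1(p),X_2(p))$ form a locally Lipschitz surface. The union of these cosets has dimension at most $5$.
\end{proof}

\begin{proposition}\label{pr:count}
A generic isometry has finitely many contacts. The numbers $m_+$ of attracting contacts and $m_-$ of repelling contacts satisfy
$$m_++\varepsilon m_-=1+\varepsilon .$$
\end{proposition}

\begin{proof}
Let $F_1=A\Psi_1$ and $F_2=\Psi_2A^{-1}$. Their fixed point sets are compact by Lemma \ref{lm:ext}. By genericity they consist of contacts, which are isolated. So they are finite.

Suppose first that there is no contact of the third kind, so that $F_1$ has no fixed point on $\Sigma_1^*$. Identify $\cB$ with $\R^3$. Let $d$ be the degree of the map $y\mapsto y-F_1(y)$ from $\Sigma_1^*$ to $\R^3\setminus\{0\}$. Since $F_1$ is bounded, the same map has degree $1$ on a large sphere. The sum of the indices of $F_1$ is therefore $i_1=1-d$.

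The map $F_1:\Sigma_1^*\to A\Sigma_2^*$ has degree $\varepsilon$ and inverse $F_2$, and the antipodal map of $S^2$ has degree $-1$. So $y\mapsto y-F_2(y)$ has degree $-\varepsilon d$ on $A\Sigma_2^*$. The sum of the indices of $F_2$ is $i_2=1+\varepsilon d$, and thus
\begin{equation}\label{eq:lef}
i_1+\varepsilon i_2=1+\varepsilon .
\end{equation}
By Lemma \ref{lm:index}, an attracting contact contributes $1$ to the left-hand side, and a repelling contact contributes $\varepsilon$.

Now let $\xi$ be a contact of the third kind. In a small neighborhood $W$ of $\xi$, both $E_1$ and $AE_2$ coincide with the complement of $\HH^3$. Let $\beta$ be a homeomorphism of $\cB$, supported in $W$, which moves points radially towards $o$ and does not fix $\xi$. Replace $\Sigma_1^*$, $F_1$, $F_2$ by $\beta\Sigma_1^*$, $F_1\beta^{-1}$, $\beta F_2$. The fixed points outside $W$ do not change.

In $W$ we have $F_1\beta^{-1}=Af\circ\theta$. Its only fixed point there is $\xi$. This is now an interior point, and its index is that of $Af$. The map $\beta F_2$ has no fixed point $y$ in $W$. Indeed, $F_2(y)$ is ideal and $y\notin\HH^3$, so $\beta$ would fix $F_2(y)$. This gives $y=F_2(y)=\xi$, whereas $\beta(\xi)\neq\xi$.

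After this modification at each contact of the third kind, \eqref{eq:lef} applies and gives the result.
\end{proof}

We say that a plane in $\R^{3,1}$ is \emph{Lorentzian} if it contains a timelike vector.

\begin{proposition}\label{pr:two}
No isometry has two attracting contacts which span a Lorentzian plane.
\end{proposition}

\begin{proof}
A proper subspace of $\R^{3,1}$ that contains a timelike vector is fixed pointwise by a reflection of $\HH^3$.

Suppose that $A$ has two such contacts. By (C2) we may assume that $A$ reverses the orientation. By (C1) and Lemma \ref{lm:generic} we may also assume that $A$ is generic. Then $m_-=m_+\ge2$, so $A$ has a third contact.

Let $R$ be a reflection that fixes vectors representing these three contacts. Then $RA$ preserves the orientation and has at least three contacts. So does a nearby generic isometry. This contradicts $m_++m_-=2$.
\end{proof}

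\subsection{Proof of Theorem \ref{tm:rigid}}

Let $p,q$ be distinct points of $\Sigma_1\setminus Z$. We call them \emph{separated} if at least one of them is not of type $\III$, or if $D(n_i(p))$ and $D(n_i(q))$ have disjoint closures for both $i=1$ and $i=2$. In this case $X_i(p)$ and $X_i(q)$ span a Lorentzian plane. For the pair of types $\infty$ and $\III$, this uses Lemma \ref{lm:dual}(1).

\begin{lemma}\label{lm:prod}
If $p$ and $q$ are separated, then $\la X_1(p),X_1(q)\ra=\la X_2(p),X_2(q)\ra$.
\end{lemma}

\begin{proof}
We associate to $p$ a path $(v_1(s),v_2(s))$, $s\ge0$, starting at $(X_1(p),X_2(p))$.
\begin{itemize}
\item In type $I$, $v_1=\cosh s\,p+\sinh s\,n$ and $v_2=f(p)$, where $n$ is the outward unit normal of a support plane at $p$.
\item In type $\infty$, $v_1=e^sX_1(p)$ and $v_2=X_2(p)$.
\item In type $\III$, $v_2\in\dS^3$ moves from $n_2(p)$ radially away from $o_2$ at unit speed, and $v_1=\Psi_2(v_2)$.
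\end{itemize}
If $s>0$ and $Av_2(s)=v_1(s)$, then $v_1(s)$ is an attracting contact of $A$.

Suppose that the two products differ. Exchanging the domains if necessary, we assume that the first one is larger. Fix $(w_1,w_2)$ on the path of $q$, with a small positive parameter, and let $c_i(s)=\la v_i(s),w_i\ra$. Then $c_1(0)>c_2(0)$.

\emph{Case 1: one of the points, say $p$, is not of type $\III$.} Then $v_2$ is constant, and it spans a Lorentzian plane with $w_2$. Let $\ell=p+n$ in type $I$, and $\ell=X_1(p)$ in type $\infty$. We have $\la\ell,w_1\ra<0$. This is clear if $w_1$ is timelike. If $w_1$ is null, it holds because $[\ell]\neq q$. If $w_1$ is spacelike, it follows from \eqref{eq:incl} and Lemma \ref{lm:dual}(1). So $c_1(s)\to-\infty$, and $c_1(s)=c_2(s)$ for some $s>0$.

\emph{Case 2: both points are of type $\III$.} By \eqref{eq:incl}, applied to $\Psi_2$, the disks $D(v_1(s))$ and $D(w_1)$ have disjoint closures for all $s$. So $c_1<-1$. The disks $D(v_2(s))$ increase to the sphere minus a point. At the first time $s_0$ when they touch $D(w_2)$, we have $c_2(s_0)=-1$. So $c_1(s)=c_2(s)$ for some $s\in(0,s_0)$.

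In both cases the pairs $(v_1(s),w_1)$ and $(v_2(s),w_2)$ have the same Gram matrix, of signature $(1,1)$. Some $A\in O(3,1)$ maps the second pair to the first. It preserves time orientation, since the $v_i(s)$ are future causal in Case 1, and the $v_i(s)+w_i$ are future timelike in Case 2. This contradicts Proposition \ref{pr:two}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{tm:rigid}}]
It suffices to find an isometry $A$ with $AX_1=X_2$. Indeed, in type $\III$, $x_i$ is the only point of $\HH^3$ orthogonal to $n_i$ and to the image of $dn_i$. So $A=f$ on $\Sigma_1\setminus Z$, and this set is dense because $Z$ has zero area.

If there is no component of type $\III$, then Lemma \ref{lm:prod} applies to all pairs. The spans of the images of $X_1$ and $X_2$ contain timelike vectors, so they are non-degenerate. Hence $X_1(p)\mapsto X_2(p)$ extends to an element of $O(3,1)$. It preserves time orientation, since these vectors are future causal.

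Suppose that there is a component $S$ of type $\III$. If $S=\Sigma_1$, the domains are compact and the statement is the uniqueness theorem of \cite{S1}. Otherwise $S$ accumulates on a point of $Z$. Given finitely many points $p_j\notin Z$, Lemma \ref{lm:dual} then provides a non-empty open set $O\subset S$ whose points are separated from all the $p_j$.

By \eqref{eq:gauss}, $X_i(O)$ spans $\R^{3,1}$. So Lemma \ref{lm:prod} shows that the vectors $X_1(p_j)$ and the vectors $X_2(p_j)$ satisfy the same linear relations. There is therefore a linear automorphism $A$ with $AX_1=X_2$. Choosing the $X_1(p_j)$ to be a basis and using Lemma \ref{lm:prod} again, we see that $A\in O(3,1)$. It preserves time orientation, because $n_i(p)+n_i(q)$ is future timelike for separated $p,q\in S$.
\end{proof}

\section{Convex co-compact manifolds}

We use two classical facts on convex co-compact groups with non-empty domain of discontinuity. Their limit sets have zero area \cite{A2}. Moreover, an isomorphism induced by an orientation-preserving homeomorphism of the compactified quotient manifolds is the conjugation by a quasiconformal homeomorphism of $\CP^1$ \cite[Theorem 8.1]{Ma}.

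\begin{proof}[\textbf{Proof of Theorem \ref{tm:cc}}]
Write $N_i=\Omega_i/\Gamma_i$, and let $\Lambda_i$ be the limit set of $\Gamma_i$. A lift of $f$ restricts to a homeomorphism $\tilde f:\Sigma_1\setminus\Lambda_1\to\Sigma_2\setminus\Lambda_2$, equivariant under an isomorphism $\rho:\Gamma_1\to\Gamma_2$. The compactification of $\HH^3/\Gamma_i$ is obtained from $\bar N_i$ by adding collars. So $\rho$ is the conjugation by a quasiconformal map $F$. We extend $\tilde f$ by $F$ on $Z=\Lambda_1$.

This extension is continuous. Indeed, let $p_k\in\Sigma_1\setminus\Lambda_1$ converge to $\xi\in\Lambda_1$. Write $p_k=\gamma_kq_k$, with $\gamma_k\in\Gamma_1$ and with $q_k$ in a compact subset of $\Sigma_1\setminus\Lambda_1$. By the convergence property of Kleinian groups, $\gamma_k\to\xi$ locally uniformly on $\overline{\HH^3}\setminus\Lambda_1$. Conjugating by $F$, we see that $\rho(\gamma_k)\to F(\xi)$ on $\CP^1\setminus\Lambda_2$, hence locally uniformly on $\overline{\HH^3}\setminus\Lambda_2$. So $\tilde f(p_k)=\rho(\gamma_k)\tilde f(q_k)\to F(\xi)$.

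Cover $Z$ by disks $W_j$ of radius $\delta$, centered on $Z$ and with bounded overlap. By quasiconformality, $(\diam F(W_j))^2\le C\,\mathrm{area}\,F(W_j)$. Both $Z$ and $F(Z)$ are compact sets of zero area, so
$$\sum_j\big((\diam W_j)^2+(\diam F(W_j))^2\big)\to0\qquad\text{as }\delta\to0 .$$
This is condition (a) of Definition \ref{df:equiv}. Condition (b) holds by hypothesis; the components of type $\III$ are complete since they cover closed surfaces.

By Theorem \ref{tm:rigid}, $\tilde f$ is the restriction of an isometry. This isometry is $\rho$-equivariant, so it descends to an isometry $N_1\to N_2$. The latter is homotopic to $f$ because $\bar N_2$ is aspherical.
\end{proof}

\section{Convex domains in $\HH^3$}

We now prove Theorem \ref{tm:main}. A realization is only assumed to be continuous along $\cC$. One estimate will control it there, both for uniqueness and for existence.

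\subsection{An integral estimate}

Let $o$ be an interior point of a convex domain $\Omega$. Let $\Theta=\min(r,1)\,\theta$, a continuous map from $\overline{\HH^3}$ to the unit ball of $o^\perp$. On $\HH^3$ it satisfies $|d\Theta|\le Ce^{-r}$.

Let $D$ be a conformal disk, and let $\phi:D\to\Sigma$ be an embedding which realizes data of one of the three types. In type $\III$ we assume that the curvature $K$ of the complete metric $h$ is at least $-\kappa$.

\begin{lemma}\label{lm:est}
There is a measure $\mu$ on $D$, of mass at most $4\pi$, such that every Borel set $E\subset D$ of $h_0$-diameter at most $R$ satisfies
$$\int_E|d(\Theta\circ\phi)|_{h_0}\,dA_{h_0}\le C\mu(E)^{1/2}.$$
The constant $C$ depends only on $R$ and $\kappa$. In particular it does not depend on $o$.
\end{lemma}

\begin{proof}
In type $\infty$, let $\mu$ be the pull-back of the area of $S^2$. In type $I$, let $\mu=e^{-2r}dA_h$, and use \eqref{eq:area}. In both cases the Dirichlet energy of $\Theta\circ\phi$ on $E$ is at most $C\mu(E)$. The energy is conformally invariant, so the Cauchy--Schwarz inequality gives the result.

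In type $\III$, let $\mu=e^{-2r}\tr b\,dA_h$, and use \eqref{eq:mean}. We may take $D=\DD$ and $E\subset\{|z|\le r_0\}$, where $r_0<1$ depends only on $R$. Write $h=v^{-2}|dz|^2$, and let $da$ be the Euclidean area. By \eqref{eq:yau}, $v\le\sqrt\kappa$. On $\{r\le1\}$, the Euclidean gradient of $\Theta\circ\phi$ is at most $Cv^{-1}\tr b$. So this part of $E$ contributes at most $C\mu(E)\le C'\mu(E)^{1/2}$.

For the other part, let
$$Y=\frac{\mathrm{grad}_h\sinh\tau}{\sinh r},\qquad Q=\tr b-h(bY,Y).$$
Recall that $\sinh\tau=-\la o,n\ra$ and $\cosh r=-\la o,x\ra$. Decomposing $o$ along $x$, $n$ and the image of $dn$, and using \eqref{eq:gauss}, we find
$$|Y|_h^2=1-\frac{\sinh^2\tau}{\sinh^2r},\qquad dr=h(bY,\cdot),\qquad\dv_hY=Q\coth r-2\,\frac{\sinh\tau}{\sinh r}.$$
In particular $0\le Q\le\dv_hY+2$. The operator $M=1-Y\otimes Y$ is positive and $Q=\tr(bM)$, so
$$\sinh^2r\;|d(\theta\circ\phi)|_h^2=|dx|_h^2-|dr|_h^2=\tr(bMb)\le Q\tr b .$$
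By the Cauchy--Schwarz inequality, $E\cap\{r\ge1\}$ contributes at most $C(\int_EQ\,da)^{1/2}\mu(E)^{1/2}$.

It remains to bound $\int_EQ\,da$. Let $\chi\ge0$ be a fixed smooth function with compact support in $\DD$, equal to $1$ on $\{|z|\le r_0\}$. In the rest of this proof, $\nabla$ and $\Delta$ are Euclidean. Since $|Y|_h\le1$, an integration by parts gives
$$\int\chi\,\dv_hY\,da=-\int d(\chi v^2)(Y)\,dA_h\le\int\big(v|\nabla\chi|+2\chi|\nabla v|\big)\,da .$$
From $K=v\Delta v-|\nabla v|^2$ we get $2|\nabla v|^2=\frac12\Delta(v^2)-K$. Hence
$$2\int\chi|\nabla v|^2\,da\le\int\Big(\frac12v^2\Delta\chi+\kappa\chi\Big)\,da\le C .$$
These two inequalities bound $\int\chi Q\,da$.
\end{proof}

Let $\HH^\pm$ be the upper and lower half-planes. Let $T:\HH^\pm\to D$ be a diffeomorphism which is bi-Lipschitz for the hyperbolic metrics, and let $\nu=T^*\mu$. Consider an interval $J\subset\R$, a number $\delta\le|J|$, and a Borel set $E\subset\HH^\pm\cap(J\times[-\delta,\delta])$. The Whitney squares $W$ of $\HH^\pm$ which meet $E$ have bounded hyperbolic diameter, and their total area is at most $C|J|\delta$. So Lemma \ref{lm:est} gives
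\begin{equation}\label{eq:strip}
\int_E|\nabla(\Theta\circ\phi\circ T)|\,da\le C\sum_W\diam(W)\,\nu(E\cap W)^{1/2}\le C\big(|J|\,\delta\,\nu(E)\big)^{1/2}.
\end{equation}
Here $C$ depends only on $\kappa$ and on the bi-Lipschitz constant.

\subsection{Uniqueness}\label{ssc:unique}

Let $\varphi_\pm:\HH^\pm\to D_\pm$ be Riemann maps such that the welding $\Phi=\varphi_-^{-1}\circ\varphi_+:\RP^1\to\RP^1$ fixes $0,1,\infty$. Since $\cC$ is a quasi-circle, $\Phi$ is quasisymmetric. Its Beurling--Ahlfors extension $\hat\Phi$ to $\HH^-$ is bi-Lipschitz for the hyperbolic metric, with a constant that depends only on the quasisymmetry constant \cite[Chapter IV]{A1}. Let $T$ be the homeomorphism of $\CP^1$ equal to $\varphi_+$ on $\HH^+$ and to $\varphi_-\circ\hat\Phi$ on $\HH^-$.

Given a realization $\phi$, consider the homeomorphism $\psi=\theta\circ\phi\circ T:\CP^1\to S^2$. It is locally Lipschitz off $\RP^1$. Let $\nu$ be the sum of the two measures in \eqref{eq:strip}. Its mass is at most $8\pi$, and $\nu(\RP^1)=0$. For $a\in\R$, let $W(a,\delta)=[a-\delta,a+\delta]\times[-\delta,\delta]$. By \eqref{eq:strip} and Fubini's theorem, there is $t\in(\delta,2\delta)$ with
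\begin{equation}\label{eq:loop}
\mathrm{length}\,\psi(\partial W(a,t))\le C\,\nu\big(W(a,2\delta)\setminus W(a,\delta)\big)^{1/2}.
\end{equation}
Here we use that $\psi$ is continuous at the two real points of $\partial W(a,t)$. The constant now also depends on a lower bound for $d(o,\partial\Omega)$. The same estimate holds near $\infty$, in the coordinate $-1/z$.

\begin{proof}[\textbf{Proof of Theorem \ref{tm:main}(1)}]
Let $\phi_1,\phi_2$ be two realizations. Put $f=\phi_2\circ\phi_1^{-1}$ and $Z=\phi_1(\cC)$. By Theorem \ref{tm:rigid}, we only need to check condition (a) of Definition \ref{df:equiv}. We use the covering argument that proves Lusin's condition for monotone Sobolev maps, see \cite{MM}.

A small Jordan domain in $S^2$ has diameter at most the length of its boundary. By uniform continuity and \eqref{eq:loop}, for small $\delta$,
$$\big(\diam\psi_i(W(a,\delta))\big)^2\le C\,\nu_i(W(a,2\delta)),\qquad i=1,2 .$$
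Sum over the points $a\in\delta\mathbb Z$ of a bounded interval. The total is at most $C(\nu_1+\nu_2)(\{|\mathrm{Im}\,z|\le2\delta\})$, which tends to $0$ with $\delta$. So the curve $(\psi_1,\psi_2)(\RP^1)$, which is the graph of $f|_Z$, has zero $2$-dimensional Hausdorff measure.
\end{proof}

\subsection{Fuchsian approximation of the metrics}

We call a metric of type $I$ or $\III$ \emph{admissible} if it satisfies the hypothesis of Theorem \ref{tm:main}(2). In this subsection $\Delta$ is the Laplacian of $h_0$ on $\DD$, and $\rho$ is the $h_0$-distance to $0$. The curvature form of $e^{2u}h_0$ is $-(1+\Delta u)\,dA_{h_0}$.

Suppose that a metric is a constant multiple of $h_0$ outside a ball about $0$, and that the non-trivial elements of a cocompact Fuchsian group move $0$ far enough. Copying the metric onto all translates of the ball gives an invariant metric, which we call a \emph{periodization}.

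\begin{lemma}\label{lm:approx}
Let $h$ be an admissible metric on $\DD$. There are conformal metrics $h_k$, converging smoothly to $h$ on compact sets, such that each $h_k$ is a constant multiple of $h_0$ outside a compact set and has admissible periodizations. In type $\III$, their curvatures lie in $[-\kappa',1-\epsilon]$, with $\kappa'$ independent of $k$.
\end{lemma}

\begin{proof}
Write $h=e^{2u}h_0$.

\emph{Type $I$.} We take a minimum, as in \cite[Section 5]{CS}. The curvature condition reads $\Delta u<e^{2u}-1$, and $u\ge0$ by \eqref{eq:yau}. Let $\delta=1/k$. Choose a smooth non-increasing function $w(\rho)$ with $w''<\delta$, equal to a constant larger than $u+3\delta$ on $\{\rho\le k\}$, and equal to $\delta$ for large $\rho$. Both $u+2\delta$ and $w$ satisfy the curvature condition.

Let $u_k$ be a concave regularized minimum of these two functions. It differs from their minimum only on a compact set, where they are nearly equal. There $\Delta u_k$ is at most a convex combination of $\Delta u$ and $\Delta w$. So the strict inequality persists if the regularization is fine enough, and we take $h_k=e^{2u_k}h_0$.

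\emph{Type $\III$.} Let $\kappa=1/\epsilon$, so that $e^{-2u}\le\kappa$ by \eqref{eq:yau}. Let $R=k+2+2\pi\sqrt\kappa$. Choose a cut-off function $\eta$ with values in $[0,1]$, equal to $1$ on $\{\rho\le R\}$ and to $0$ on $\{\rho\ge R+1\}$. Let $M=1+\sup|\Delta(\eta u)|$. We take a smooth non-decreasing function $w(\rho)$ such that:
\begin{itemize}
\item $w$ vanishes exactly on $[0,k]$, and is constant for large $\rho$;
\item $w''\ge0$ on $[0,R+1]$, $w'\ge M$ on $[k+1,R+1]$, and $w''\ge-1$ everywhere;
\item $w'+|w''|\le C_0e^{2w}$, where $C_0\geq 1$ is an absolute constant.
\end{itemize}
To construct it, fix a smooth convex function $w_0$ on $(-\infty,1)$ which vanishes exactly on $(-\infty,0]$ and has $w_0''=(1-t)^{-2}$ near $1$. It satisfies the last inequality. Follow $w_0(\rho-k)$ until the slope reaches $M$, and then cut off $w''$ on a very short interval. After $R+1$, let the slope decrease slowly to $0$.

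Let $h_k=e^{2(\eta u+w)}h_0$, with curvature $K_k$. Then $h_k\ge h_0/\kappa$. Since $\Delta w=w''+w'\coth\rho$, we have $K_k\ge-3C_0\kappa$ everywhere, and $K_k\le0$ on $\{\rho\ge k+1\}$. Moreover
\begin{equation}\label{eq:compare}
h_k\ge h\quad\text{and}\quad K_k\,dA_{h_k}\le K\,dA_h\qquad\text{on }\{\rho\le R\}.
\end{equation}
In particular $K_k\le1-\epsilon$.

Suppose that a periodization has a closed geodesic of length at most $2\pi$ in $\DD$. Its injectivity radius attains a minimum, so Klingenberg's lemma provides a simple such geodesic. This geodesic bounds a disk $G$ of total curvature $2\pi$. After a translation by the group, $G$ meets $\{\rho<k+1\}$. Its $h_0$-diameter is at most $\pi\sqrt\kappa$, so $G\subset\{\rho\le R\}$. By \eqref{eq:compare},
\begin{equation}\label{eq:bad}
\mathrm{area}_h(G)>2\pi,\qquad\mathrm{length}_h(\partial G)<2\pi .
\end{equation}
The second inequality is strict because otherwise $\partial G$ would lie in $\{\rho\le k\}$, and would be a closed geodesic of $h$.

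Take a shortest loop in $(\DD\setminus\mathrm{int}\,G,h)$ homotopic to $\partial G$. It exists because $h\ge h_0/\kappa$. It is simple, and it bounds a locally convex compact disk $G'\supset G$. This disk has curvature at most $1$ and no closed geodesic shorter than $2\pi$, so it is a CAT(1) space \cite[Proposition II.4.16]{BH}. By Reshetnyak's majorization theorem \cite{Re}, the loop $\partial G$ extends to a $1$-Lipschitz map from a convex region of a unit hemisphere to $G'$. The image of this map contains $G$, which contradicts \eqref{eq:bad}.
\end{proof}

\subsection{Existence}

We use three known results.

\begin{theorem}[{\cite[Proposition 9.1]{BDMS}}]\label{tm:qs}
A quasisymmetric homeomorphism of $\RP^1$ is a uniform limit of uniformly quasisymmetric homeomorphisms, each of which conjugates two Fuchsian actions of a closed surface group.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.6]{CS}}]\label{tm:qf}
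Let $S$ be a closed surface of genus at least $2$. On each boundary component of $S\times[0,1]$, prescribe a conformal structure at infinity, or a smooth induced metric of curvature greater than $-1$, or a smooth third fundamental form of curvature less than $1$ whose contractible closed geodesics are longer than $2\pi$. These data are realized by a convex piece of a quasifuchsian manifold, with smooth strictly convex boundary.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme 5.6]{S1}}]\label{tm:deg}
Let $n_k:\DD\to\dS^3$ be spacelike immersions whose induced metrics have curvature at most $1-\epsilon$ and converge smoothly on compact sets to a Riemannian metric $h$. Suppose that their $1$-jets at a point $z$ converge, but that no subsequence converges smoothly near $z$. Then there is a maximal unit speed geodesic $\gamma$ of $h$ such that a subsequence of $n_k\circ\gamma$ converges to a unit speed geodesic of $\dS^3$.
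\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{tm:main}(2)}]
If both sides have type $\infty$, we take $\Omega=\HH^3$. So we may assume that $D_-$ has type $I$ or $\III$. We pull the metrics back to $\HH^\pm$ by $\varphi_\pm$, and we pass to subsequences freely.

\emph{Step 1: the approximating domains.} Let $\Phi_k\to\Phi$ be given by Theorem \ref{tm:qs}, normalized to fix $0,1,\infty$. Surface groups are residually finite. So after passing to finite-index subgroups, we can periodize the $k$-th metrics of Lemma \ref{lm:approx} under the two Fuchsian groups conjugated by $\Phi_k$.

We apply Theorem \ref{tm:qf} and lift to $\HH^3$. This gives convex domains $\Omega_k$ and equivariant maps $x_{k,\pm}:\HH^\pm\to\Sigma_k$ which realize the periodized data. These maps extend continuously to homeomorphisms from $\RP^1$ to the limit set, and by equivariance $x_{k,+}=x_{k,-}\circ\Phi_k$ on $\RP^1$. Let $\phi_k:\CP^1\to\Sigma_k$ be the homeomorphism equal to $x_{k,+}$ on $\HH^+$ and to $x_{k,-}\circ\hat\Phi_k$ on $\HH^-$. The maps $\hat\Phi_k$ are uniformly bi-Lipschitz and converge to $\hat\Phi$.

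\emph{Step 2: local bounds.} We claim that on a side of type $\III$, the operators $b_k$ and all their derivatives are locally bounded. We use the condition on closed geodesics as in \cite{HR,S1}.

If the claim fails near a point $z$, we normalize the $1$-jets of the normals $n_k$ at $z$ by isometries, and apply Theorem \ref{tm:deg}. The geodesic $\gamma$ is defined on $\R$, and spacelike geodesics of $\dS^3$ are $2\pi$-periodic. So for $a=\gamma(s)$ and $a'=\gamma(s+2\pi)$, the sequences $n_k(a)$ and $n_k(a')$ have the same limit.

Write $n_k=\sinh\tau_k\,o+\cosh\tau_k\,\omega_k$, for any fixed $o\in\HH^3$. Lift the short arc from $\omega_k(a)$ to $\omega_k(a')$, starting at $a$. By \eqref{eq:III}, $|d\tau_k|\le\cosh\tau_k\,|d\omega_k|$. So $\tau_k$ stays bounded along the lift, and the length of the lift tends to $0$. The whole lift exists by completeness. It ends at $a'$, because $\omega_k$ is injective, as in Lemma \ref{lm:dual}(2). Hence $a=a'$ for every $s$. Thus $h$ has a closed geodesic of length at most $2\pi$, and this contradiction proves the claim.

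It follows that on every side of type $I$ or $\III$, the maps $x_{k,\pm}$ are locally uniformly Lipschitz.

\emph{Step 3: the limit domain.} Normalize so that $x_{k,-}(-i)$ is a fixed point of $\HH^3$. We may assume that $\bar\Omega_k$ converges in the projective model to a convex set $\bar\Omega$, and that $x_{k,-}$ converges locally uniformly to a map $x_-$. We show that $\bar\Omega$ has interior points. In type $\III$ this is clear, since by Step 2 the convergence is smooth and $x_-$ is a strictly convex immersion.

In type $I$, fix a closed disk $G\subset\HH^-$. The surfaces $x_{k,-}(G)$ stay in a compact subset of $\HH^3$, and $\det B=K+1$ has a positive lower bound on them. So in the projective model their Euclidean areas and Gauss curvatures are at least some $c>0$. Suppose that $\bar\Omega$ lies in a plane, with Euclidean normals $\pm e$, and fix $\delta>0$. The surface area measure of a convex body is weakly continuous \cite[Section 4.2]{Sc}. So the part of $\Sigma_k$ where the normal is at distance at least $\delta$ from $\pm e$ has area tending to $0$. The rest of $x_{k,-}(G)$ has total curvature at most $2\pi\delta^2$, hence area at most $2\pi\delta^2/c$. For small $\delta$ this is a contradiction.

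Fix an interior point $o$ of $\bar\Omega$. A fixed ball about $o$ lies in $\Omega_k$ for large $k$. When convex bodies converge to a convex body, the intrinsic distances of their boundaries converge \cite{Al}. Applied to the intersections with large balls, this shows that in type $I$ the map $x_-$ is a local isometry to $\partial\Omega$. In both types, therefore, $x_-$ is locally injective and realizes the data.

On $\HH^+$, in types $I$ and $\III$, either the same conclusion holds or $x_{k,+}$ converges locally uniformly to one ideal point. In type $\infty$, the maps $x_{k,+}$ are univalent. They omit a fixed disk, since we may assume that the support planes at $x_{k,-}(-i)$ converge. So they converge to a map which is univalent or constant. In all cases the limit $x_+$ is either constant, or is locally injective and realizes the data.

\emph{Step 4: equicontinuity.} We apply the Courant--Lebesgue argument to $\psi_k=\theta\circ\phi_k$. These maps satisfy \eqref{eq:loop} with a uniform constant. Let $a\in\R$ and $N\ge1$. Among $N$ disjoint dyadic annuli about $a$, one has measure at most $8\pi/N$. So there is a loop in $W(a,1)$ which surrounds $W(a,2^{-N})$ and whose image has length at most $C/\sqrt N$.

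For large $N$, one side of this image has diameter at most $C/\sqrt N$. It is not the image of the outside of the loop, because the outside contains a fixed disk of $\HH^-$, on which $\psi_k$ has a non-constant limit. So $\diam\psi_k(W(a,2^{-N}))\le C/\sqrt N$. The same argument applies at $\infty$.

Thus $(\psi_k)$ is equicontinuous. The spheres $\Sigma_k$ converge uniformly to $\Sigma$ as radial graphs. So $\phi_k$ converges uniformly to a map $\phi_\infty:\CP^1\to\Sigma$ of degree one, which sends $\RP^1$ to $\partial_\infty\HH^3$.

\emph{Step 5: injectivity.} A uniform limit of homeomorphisms of spheres has connected fibers. So $x_-$, being locally injective, is an embedding. In particular \eqref{eq:strip} applies to $\phi_\infty$ on $\HH^-$.

Suppose that $\phi_\infty$ maps a non-trivial compact interval $J\subset\R$ to a single point $\xi$. Let $o_j$ tend to $\xi$ along the ray from $o$; these are interior points of $\Omega$. Let $\chi_j$ be the component in the direction of $\xi$ of the map $\Theta$ based at $o_j$. Then $\chi_j(\xi)=1$, and $\chi_j\to-1$ uniformly on compact subsets of $\HH^3$. Given $\delta\in(0,|J|)$, we thus have $\chi_j\circ\phi_\infty\le0$ on $J\times\{-\delta\}$ for large $j$. Integrating along vertical segments and using \eqref{eq:strip}, we get
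$$|J|\le\int_{J\times[-\delta,0)}|\nabla(\chi_j\circ\phi_\infty)|\,da\le C(|J|\delta)^{1/2},$$
with $C$ independent of $j$ and $\delta$. This is false for small $\delta$.

So no arc of $\RP^1$ is collapsed. In particular $x_+$ is not constant, and by Step 3 it is locally injective and realizes the data. A non-trivial fiber of $\phi_\infty$ would then have to be an arc of $\RP^1$. Hence $\phi_\infty$ is a homeomorphism. With $T$ as in Section \ref{ssc:unique}, the map $\phi=\phi_\infty\circ T^{-1}$ equals $x_\pm\circ\varphi_\pm^{-1}$ on $D_\pm$. It is a realization.
\end{proof}

\section{Applications}\label{sc:appl}

\subsection{Gluing maps of quasi-circles}

We recall the setting of \cite{BDMS}. Let $K\in[-1,0)$. An oriented quasi-circle $\Lambda$ is the ideal boundary of two complete convex surfaces of constant curvature $K$, which bound a convex set. For $K=-1$ this set is the convex hull of $\Lambda$. The conformal parametrizations of the two surfaces by $\HH^\pm$ extend to homeomorphisms of the closed disks. Comparing them along $\Lambda$ gives a quasisymmetric \emph{gluing map}. For $K>-1$, the third fundamental forms define a second gluing map. It is proved in \cite{BDMS} that, in each case, every quasisymmetric homeomorphism arises.

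\begin{corollary}
Each of these gluing maps determines $\Lambda$ up to a M\"obius transformation. Each of them therefore gives a bijection from normalized quasi-circles to the universal Teichm\"uller space.
\end{corollary}

\begin{proof}
Let $\cC$ be a quasi-circle whose conformal welding is the given gluing map. If the convex set has interior points, the two parametrizations define a realization of constant curvature data on the two sides of $\cC$. Theorem \ref{tm:main}(1) then applies.

The only remaining case is that of a round circle with $K=-1$, whose gluing map is the identity. Suppose that a non-round $\Lambda$ has the same gluing map. Let $\phi$ be the corresponding realization, with $\cC=\RP^1$. For a reflection $R$, the map $z\mapsto R\phi(\bar z)$ realizes the same data. So there is an isometry $A$ with $A\phi(z)=\phi(\bar z)$ for all $z$. It is non-trivial and fixes $\Lambda$ pointwise, which forces $\Lambda$ to be round.
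\end{proof}

\subsection{A parametrization of Bers slices}

\begin{corollary}
Let $S$ be a closed surface of genus at least $2$, with a conformal structure $c$ and a hyperbolic metric $h$. There is exactly one marked quasifuchsian manifold with conformal structure $c$ on its upper boundary at infinity and with induced metric $h$ on the lower boundary of its convex core.
\end{corollary}

\begin{proof}
Existence is \cite[Theorem 1.5]{CS}. The union of the convex core and the upper end is a convex piece, also in the Fuchsian case. It has one boundary component of type $\infty$ and one of type $I$, so uniqueness follows from Theorem \ref{tm:cc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} L. V. Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem{A2} L. V. Ahlfors, Fundamental polyhedrons and limit point sets of Kleinian groups, \emph{Proc. Nat. Acad. Sci. USA} 55 (1966), 251--254.

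\bibitem{Al} A. D. Alexandrov, \emph{Selected works, Part II: Intrinsic geometry of convex surfaces}, Chapman \& Hall/CRC, 2006.

\bibitem{BDMS} F. Bonsante, J. Danciger, S. Maloni, J.-M. Schlenker, The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti-de Sitter geometry, \emph{Geom. Topol.} 25 (2021), 2827--2911.

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CS} Q. Chen, J.-M. Schlenker, The geometric data on the boundary of convex subsets of hyperbolic manifolds, arXiv:2210.11782.

\bibitem{DS} B. Dular, J.-M. Schlenker, Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, arXiv:2612.00396.

\bibitem{EM} D. B. A. Epstein, A. Marden, Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces, in \emph{Analytical and geometric aspects of hyperbolic space}, Cambridge Univ. Press, 1987.

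\bibitem{HS} Z.-X. He, O. Schramm, Fixed points, Koebe uniformization and circle packings, \emph{Ann. of Math.} 137 (1993), 369--406.

\bibitem{HR} C. Hodgson, I. Rivin, A characterization of compact convex polyhedra in hyperbolic 3-space, \emph{Invent. Math.} 111 (1993), 77--111.

\bibitem{LLR} F. Luo, Y. Luo, Z. Rao, A rigidity theorem for convex sets in hyperbolic 3-space, arXiv:2602.23558.

\bibitem{MM} J. Mal\'y, O. Martio, Lusin's condition (N) and mappings of the class $W^{1,n}$, \emph{J. Reine Angew. Math.} 458 (1995), 19--36.

\bibitem{Ma} A. Marden, The geometry of finitely generated Kleinian groups, \emph{Ann. of Math.} 99 (1974), 383--462.

\bibitem{Po} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

\bibitem{P1} R. Prosanov, Rigidity of compact Fuchsian manifolds with convex boundary, \emph{Int. Math. Res. Not.} (2023).

\bibitem{P2} R. Prosanov, Hyperbolic 3-manifolds with boundary of polyhedral type, arXiv:2210.17271.

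\bibitem{Re} Yu. G. Reshetnyak, Inextensible mappings in a space of curvature no greater than $K$, \emph{Siberian Math. J.} 9 (1968), 683--689.

\bibitem{S1} J.-M. Schlenker, Surfaces convexes dans des espaces lorentziens \`a courbure constante, \emph{Comm. Anal. Geom.} 4 (1996), 285--331.

\bibitem{S2} J.-M. Schlenker, Hyperbolic manifolds with convex boundary, \emph{Invent. Math.} 163 (2006), 109--169.

\bibitem{S3} J.-M. Schlenker, On the Weyl problem for complete surfaces in the hyperbolic and anti-de Sitter spaces, arXiv:2012.14754.

\bibitem{S4} J.-M. Schlenker, The Weyl problem for unbounded convex domains in $\HH^3$, arXiv:2106.02101.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{Y} S.-T. Yau, A general Schwarz lemma for K\"ahler manifolds, \emph{Amer. J. Math.} 100 (1978), 197--203.

\bibitem{Z1} X. Zhao, Rigidity theorems for the Weyl problem of convex surfaces in hyperbolic 3-space, arXiv:2606.15402.

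\bibitem{Z2} X. Zhao, The Weyl problem for planar CBB$(-1)$ surfaces in hyperbolic 3-space, arXiv:2610.35744.

\end{thebibliography}

\end{document}
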